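\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\Fo}{\mathfrak{o}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\disc}{\mathrm{disc}\,}
\newcommand{\back}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
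\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Orthogonal periods for $\GL(n)$]{Jacquet's Conjecture on Orthogonal Periods: the local generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local form of Jacquet's conjecture on orthogonal periods for all generic representations of $\GL_n$ over any $p$-adic field, including $p=2$. More precisely, we show that the multiplicity for the split orthogonal group exceeds the multiplicity for its non-split pure inner form by the dimension of the space of Whittaker functionals of the corresponding representation of the metaplectic double cover. The proof compares multiplicity formulas for the two forms, in which the elliptic terms cancel.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

\subsection{Main results}
Let $F$ be a finite extension of $\mathbb{Q}_p$, where $p$ is any prime, and let $G_n=\GL_n(F)$. A nondegenerate quadratic space $V$ of dimension $n$ over $F$ determines a subgroup $\RO(V)$ of $G_n$ up to conjugacy. We call $(G_n,\RO(V))$ an orthogonal model. For a smooth representation $\pi$ of $G_n$, put
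$$m(\pi,V)=\dim\Hom_{\RO(V)}(\pi,\BC).$$
Let $V_n^+$ be the split space, that is, a sum of hyperbolic planes together with the line $\langle1\rangle$ if $n$ is odd. For $n\geq3$ there is exactly one other space $V_n^-$ with the same dimension and discriminant. For $n\leq2$, terms involving $V_n^-$ are understood to be zero.

Jacquet \cite{J91} conjectured that orthogonal periods of cusp forms on $\GL_n$ detect the image of the lifting from the metaplectic double cover. The local lifting was constructed by Flicker and Kazhdan \cite{FK86}. Write $\nu=|\det|$. Every irreducible generic representation of $G_n$ has the form
\begin{equation}\label{standard}
\pi=\sigma_1\nu^{s_1}\times\cdots\times\sigma_k\nu^{s_k},\qquad s_1\geq\cdots\geq s_k,
\end{equation}
where the $\sigma_i$ are unitary discrete series and the $s_i$ are real. Following \cite{FK86}, we call $\pi$ \emph{metic} if the central character of every $\sigma_i$ is trivial at $-1$. This is the condition that describes the image of the local lifting. The local counterpart of Jacquet's conjecture is the following.

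\begin{conj}[local form of Jacquet's conjecture]\label{conj}
For an irreducible generic representation $\pi$ of $G_n$, the following are equivalent.
\begin{enumerate}
\item $m(\pi,V_n^+)\neq0$.
\item $m(\pi,V)\neq0$ for some $V$.
\item $\pi$ is metic.
\end{enumerate}
\end{conj}

Earlier work on this problem in general rank assumes $p\neq2$. Supercuspidal representations were studied by Hakim and Mao \cite{HM99} in depth zero, and by Hakim and Lansky \cite{HL12} and Hakim \cite{H13} in the tame case. Zou \cite{Zo22} then treated all supercuspidal representations, using the theory of types. The Steinberg representation was treated by Wang and Zou \cite{WZ24}. To our knowledge the conjecture was open for general discrete series when $p$ is odd, and already for supercuspidal representations when $p=2$.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for every $n$ and every $p$-adic field $F$.
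\end{thm}

We deduce this from an exact formula. Let $\Theta_\pi$ be the character of $\pi$ and $D$ the Weyl determinant of $G_n$. Define
\begin{equation}\label{w}
w(\pi)=\frac1{n!}\lim_{t\to1}\ \sum_{z\in\{\pm1\}^n}D(zt)^{1/2}\Theta_\pi(zt),
\end{equation}
where $z$ and $t$ are diagonal matrices and $t$ is regular. In the language of \cite[Section 8.1]{Wan16}, $w(\pi)$ is the sum over $a+b=n$ of $|2|^{ab}$ times the regular germ of $\Theta_\pi$ at the involution $\mathrm{diag}(I_a,-I_b)$. Put
$$\kappa=[F^\times:F^{\times2}]=4|2|^{-1},\qquad b_n=2^{-n}\kappa^{\lfloor n/2\rfloor}.$$

\begin{thm}\label{main 1}
Let $\pi$ be an irreducible generic representation of $G_n$.
\begin{enumerate}
\item We have $m(\pi,V_n^+)-m(\pi,V_n^-)=b_n\,w(\pi)$.
\item If $\pi$ corresponds, in the sense of Flicker and Kazhdan, to an irreducible genuine representation $\tilde\pi$ of the double cover of $G_n$, then
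$$m(\pi,V_n^+)-m(\pi,V_n^-)=\dim\Wh(\tilde\pi),$$
where $\Wh(\tilde\pi)$ is the space of Whittaker functionals on $\tilde\pi$.
\end{enumerate}
\end{thm}

The strategy is the one that Wan \cite{Wan16} used for the Ginzburg--Rallis model, and that originates in Waldspurger's work \cite{W10}. One expresses the multiplicities for two inner forms through the character. In a suitable combination the elliptic terms cancel, and Rodier's theorem identifies what is left with the dimension of a Whittaker space. In \cite{Wan16} what is left is the regular germ at the identity. Here it is the sum of the regular germs at all involutions, and Rodier's theorem has to be applied on the double cover.

As proposed by Prasad \cite{P18}, we work with the Euler--Poincar\'e characteristic
$$\EP(\pi,V)=\sum_i(-1)^i\dim H_i(\RO(V),\pi),$$
where $H_i(\RO(V),\pi)$ is the homology group whose dual is $\mathrm{Ext}^i_{\RO(V)}(\pi,\BC)$. Our multiplicity formula reads as follows.

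\begin{thm}\label{main 2}
Let $\pi$ be a smooth representation of $G_n$ of finite length. Then $H_*(\RO(V),\pi)$ is finite dimensional for every $V$, and
$$\EP(\pi,V_n^+)-\EP(\pi,V_n^-)=b_n\,w(\pi).$$
If $\pi$ has the form \eqref{standard}, irreducible or not, then $\EP(\pi,V)=m(\pi,V)$ for every $V$.
\end{thm}

\begin{rmk}
Theorem \ref{main 2} and Theorem \ref{main 1}(1) do not use the metaplectic group. We determine the difference of the two multiplicities, and not each multiplicity separately as \cite{Zo22} and \cite{WZ24} do in their cases. Nothing is claimed about the global conjecture.
\end{rmk}

\subsection{Organization of the paper and remarks on the proofs}
Section 2 collects notation, together with the facts that we need about quadratic spaces and the metaplectic correspondence.

The main obstacle to following \cite{Wan16} directly is that the orthogonal model is not coregular. So the trace formula of \cite{BW23} does not apply, and the formula conjectured in \cite{Wan22} has many singular terms. We avoid these terms altogether. In Section 3 we show that, on compact elements, the algebra of virtual characters of the groups $G_n$ is generated under parabolic induction by \emph{locally constant} class functions. Both sides of our formula are multiplicative, so it suffices to test them on these functions, for which no singular term occurs. A reduction of the same kind is used for $\GL_n(\mathbb{R})$ in \cite{Wan22}, where induced representations already span the Grothendieck group.

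In Section 4 we retract the building of $G_n$ onto a subcomplex on which $\RO(V)$ acts cocompactly. The filtration that we use adapts a device of Quillen and Grayson \cite{G82}.

In Section 5 we study parabolic induction and prove that the higher homology of standard modules vanishes. The homological form of the geometric lemma is used for other symmetric spaces in \cite{Y23}, and the dimension shifting is of the kind used in \cite{C23} for the Gan--Gross--Prasad models.

In Section 6 we prove the trace formula. It is a finite sum, obtained from the resolution of Schneider and Stuhler \cite{SS97}, and we evaluate it with the help of an Euler--Poincar\'e function as in \cite{K88}. In Section 7 we carry out the cancellation and prove the three theorems.

\section{Preliminaries}

\subsection{Notation and conventions}
Let $\Fo$, $\varpi$, $q$ and $\mathrm{val}$ be the ring of integers, a uniformizer, the cardinality of the residue field and the valuation of $F$. Representations are smooth and complex, and parabolic induction and Jacquet functors are normalized.

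Let $\CR_n$ be the complexified Grothendieck group of representations of $G_n$ of finite length. Parabolic induction makes $\CR=\bigoplus_{n\geq0}\CR_n$ a commutative algebra. A representation of the form \eqref{standard}, irreducible or not, is called a \emph{standard module}. By \cite{Ze80}, the standard modules form a basis of $\CR$, so $\CR$ is the polynomial algebra on the essentially discrete series.

For a $p$-adic group $H$, the functors $H_i(H,\cdot)$ are the derived functors of coinvariants. We use the K\"unneth formula and the following standard facts.
\begin{itemize}
\item A representation compactly induced from a compact open subgroup is projective.
\item If $z$ is central in $H$ and $z-1$ is invertible on $\rho$, then $H_*(H,\rho)=0$.
\item (Shapiro's lemma.) Let $S=L\ltimes U$ be an algebraic subgroup of a reductive group $H$, with $L$ reductive and $U$ unipotent. Let $\delta_S(l)$ be the absolute value of the determinant of $\mathrm{Ad}(l)$ on the Lie algebra of $U$. Then, with unnormalized compact induction,
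\begin{equation}\label{shapiro}
H_*(H,\mathrm{ind}_S^H\rho)=H_*(L,\rho_U\otimes\delta_S^{-1}).
\end{equation}
\end{itemize}

\subsection{Quadratic spaces}
We regard a quadratic space as a space with a nondegenerate symmetric bilinear form $\langle\,,\rangle$. Fix a nontrivial additive character $\psi$ of $F$, and let $\gamma(V)$ be the Weil index \cite{We64}. It has the following properties.
\begin{itemize}
\item $\gamma$ is a character of the Witt group.
\item Two non-isometric spaces with the same dimension and discriminant have opposite Weil indices.
\item If $V$ has even dimension and discriminant $d$, then $\gamma(aV)=(a,d)\gamma(V)$, where $(a,d)$ is the Hilbert symbol.
\item If $V$ comes from a space over a finite extension $K$ by composing the form with $\tr_{K/F}$, then $\gamma(V)$ is the Weil index of that space with respect to $\psi\circ\tr_{K/F}$.
\end{itemize}
Put $\beta=\sum_{a\in F^\times/F^{\times2}}\gamma(\langle a\rangle)$. Then
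\begin{equation}\label{beta}
\beta^2=\sum_{a,d}\gamma(a\langle1,-d\rangle)=\sum_d\gamma(\langle1,-d\rangle)\sum_a(a,d)=\kappa .
\end{equation}
Sums over $V$ are always taken over the isometry classes of spaces of dimension $n$.

\begin{lem}\label{weil}
Let $e$ be a function on isometry classes such that $e(aV)=e(V)$ for all $a\in F^\times$. Then $\sum_V\gamma(V)e(V)$ equals $e(V_n^+)-e(V_n^-)$ if $n$ is even, and $\beta\,(e(V_n^+)-e(V_n^-))$ if $n$ is odd.
\end{lem}

\begin{proof}
Let $n$ be even. The terms with discriminant $d\neq1$ cancel under $V\mapsto aV$, where $(a,d)=-1$. The remaining spaces are $V_n^\pm$, with Weil index $\pm1$. If $n$ is odd, the spaces $aV_n^\pm$ with $a\in F^\times/F^{\times2}$ represent each class once, and $\gamma(aV_n^\pm)=\pm\gamma(\langle a\rangle)$.
\end{proof}

\subsection{The metaplectic correspondence}
Let $\tilde G_n$ be the untwisted double cover of $G_n$ of Kazhdan and Patterson \cite{KP84}. It splits canonically over unipotent subgroups. Let $\mathbf s$ be a splitting over a small compact open subgroup. Rodier's theorem holds for $\tilde G_n$ (\cite[Section I.5]{KP84}, \cite{Pa15}): if $\tilde\pi$ is irreducible and genuine, then
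\begin{equation}\label{rodier}
\dim\Wh(\tilde\pi)=\frac1{n!}\lim_{t\to1}D(t)^{1/2}\Theta_{\tilde\pi}(\mathbf s(t)),
\end{equation}
where $t$ is diagonal and regular.

Flicker and Kazhdan say that $\pi$ and $\tilde\pi$ \emph{correspond} if their characters satisfy a certain identity on every maximal torus. We need this identity only for regular diagonal $t$ close to $1$, where it reads
\begin{equation}\label{FK}
D(t^2)^{1/2}\Theta_{\tilde\pi}(\mathbf s(t^2))=b_n\sum_{z\in\{\pm1\}^n}D(zt)^{1/2}\Theta_\pi(zt).
\end{equation}
The value of the constant can be checked on principal series, for which the two sides tend to $n!\,\kappa^{\lfloor n/2\rfloor}$ and $b_n2^nn!$. As in \cite[Section 22]{FK86}, equations \eqref{rodier} and \eqref{FK} give
\begin{equation}\label{whittaker}
\dim\Wh(\tilde\pi)=b_n\,w(\pi).
\end{equation}
The following is part of \cite[Theorem 26.1]{FK86}. See \cite{W91} for the general case of the fundamental lemma on which it rests, and \cite{Zo23} for a recent account.

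\begin{thm}[Flicker--Kazhdan]\label{lift}
A unitary discrete series of $G_n$ whose central character is trivial at $-1$ corresponds to a genuine discrete series of $\tilde G_n$.
\end{thm}

\begin{cor}\label{positive}
If $\sigma$ is such a discrete series of $G_n$, then $w(\sigma)>0$.
\end{cor}

\begin{proof}
By \eqref{whittaker}, it suffices to show that a genuine discrete series $\tilde\sigma$ is generic. We recall the argument, which goes back to \cite{J77} in the linear case. Let $N$ be the upper unitriangular group and $\psi_N$ its standard generic character. The matrix coefficients of $\tilde\sigma$ are Harish-Chandra Schwartz functions modulo the center \cite{L12}, so they are integrable on $N$. Let $N_k\subset N$ consist of the matrices whose off-diagonal entries lie in the last $k$ columns, and put
$$\ell_k(v,v')=\int_{N_k}(\tilde\sigma(u)v,v')\,\psi_N(u)^{-1}\,du .$$
We have $N_{k+1}=N_k\rtimes U$ with $U\simeq F^{n-k-1}$. The group $G_{n-k-1}$ normalizes $(N_k,\psi_N)$ and permutes the nontrivial characters of $U$ transitively.

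Suppose that $\ell_{k+1}=0$. Then the Fourier transform of the continuous integrable function $u\mapsto\ell_k(\tilde\sigma(u)v,v')$ on $U$ vanishes at every nontrivial character, hence everywhere. So $\ell_k=0$. Since $\ell_0$ is the inner product, we conclude that $\ell_{n-1}\neq0$. This gives a nonzero Whittaker functional.
\end{proof}

\section{Characters on Compact Elements}

\subsection{The algebra of characters}
Let $\CP_n$ be the compact set of monic polynomials of degree $n$ in $\Fo[T]$ whose constant term is a unit. These are the characteristic polynomials of the compact elements of $G_n$. For $\pi\in\CR_n$ and a separable $P\in\CP_n$, put
$$\Phi_\pi(P)=|\disc P|^{1/2}\,\Theta_\pi(g)=D(g)^{1/2}\Theta_\pi(g),$$
where $g$ is any element with characteristic polynomial $P$. For functions $\Phi_1$, $\Phi_2$ on the separable elements of $\CP_{n_1}$, $\CP_{n_2}$, define
$$(\Phi_1*\Phi_2)(P)=\sum_{P=P_1P_2,\ \deg P_i=n_i}\Phi_1(P_1)\Phi_2(P_2).$$
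The formula for an induced character \cite{vD72} says that $\Phi_{\pi_1\times\pi_2}=\Phi_{\pi_1}*\Phi_{\pi_2}$. Hence the spaces $\CQ_n=\{\Phi_\pi\mid\pi\in\CR_n\}$ form a graded algebra $\CQ$, which is a quotient of $\CR$.

For a locally constant function $\varphi\in C^\infty(\CP_n)$, write $[\varphi]$ for the function $P\mapsto|\disc P|^{1/2}\varphi(P)$. Let $\CI_n$ be the span of the products $[\varphi_1]*\cdots*[\varphi_k]$ of total degree $n$ with $k\geq2$ factors of positive degree. Elements of $\CI_n$ vanish on irreducible polynomials.

\subsection{Generators}
\begin{lem}\label{local}
\begin{enumerate}
\item For every $\pi\in\CR_n$ there is $\varphi\in C^\infty(\CP_n)$ such that $\Phi_\pi-[\varphi]\in\CI_n$.
\item If $\varphi\in C^\infty(\CP_n)$ vanishes on irreducible polynomials, then $[\varphi]\in\CI_n$.
\end{enumerate}
\end{lem}

\begin{proof}
A locally constant function on a product of compact totally disconnected spaces is a finite sum of products of locally constant functions. Therefore $\CI_n$ is stable under pointwise multiplication by $C^\infty(\CP_n)$. Since $\CP_n$ is compact, it suffices to prove both assertions near a given point $P_0=\prod_iS_i^{k_i}$, where the $S_i$ are distinct and irreducible.

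Let $t$ be semisimple with characteristic polynomial $P_0$. Its centralizer is $\prod_i\GL_{k_i}(K_i)$, where $K_i=F[T]/(S_i)$. By Hensel's lemma, every separable $P$ close to $P_0$ is the characteristic polynomial of an element $t\exp X$, where $X=(X_i)\in\prod_i\mathfrak{gl}_{k_i}(K_i)$ is regular semisimple and close to $0$. The characteristic polynomials $R_i\in K_i[T]$ of the $X_i$ are determined by $P$, and factorizations of $P$ correspond bijectively to families of factorizations of the $R_i$. Moreover $|\disc P|$ is a constant multiple of $\prod_i|\disc R_i|_{K_i}$, and the same holds for each factor of $P$.

By Harish-Chandra \cite{HC99}, $\Theta_\pi(t\exp X)$ is a linear combination of Fourier transforms of nilpotent orbital integrals. By Howe \cite{Ho74}, these Fourier transforms are induced from constant functions on Levi subalgebras. Explicitly, they are indexed by families of partitions $k_i=\sum_j\lambda_{ij}$, and after multiplication by $|\disc P|^{1/2}$ they are constant multiples of
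$$\prod_i\ \sum_{R_i=\prod_jR_{ij},\ \deg R_{ij}=\lambda_{ij}}\ \prod_j|\disc R_{ij}|_{K_i}^{1/2}.$$
Let $\Omega_{ij}$ be a small compact open neighborhood of $S_i^{\lambda_{ij}}$. By the previous paragraph, the displayed function agrees near $P_0$ with a constant multiple of the $*$-product of the functions $[1_{\Omega_{ij}}]$. This product either has a single factor or lies in $\CI_n$. This proves (1).

For (2), suppose first that $P_0=S_1^{k_1}$. The generators of an extension of $K_1$ of degree $k_1$ are dense in that extension, so $P_0$ is a limit of irreducible polynomials. Hence $\varphi$ vanishes near $P_0$. If there are at least two $S_i$, then near $P_0$ the function $[\varphi]$ is a multiple of the $*$-product of the $[1_{\Omega_i}]$, where $\Omega_i$ is a small neighborhood of $S_i^{k_i}$. This product lies in $\CI_n$.
\end{proof}

\begin{prop}\label{generators}
For every $n$ and every $\varphi\in C^\infty(\CP_n)$ we have $[\varphi]\in\CQ_n$. These elements generate the algebra $\CQ$.
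\end{prop}

\begin{proof}
We prove the first assertion by induction on $n$, so that we may assume $\CI_n\subset\CQ_n$. Let $\mathcal D$ be a central division algebra of degree $n$ over $F$. Through the reduced characteristic polynomial, $\varphi$ defines a locally constant class function on $\Fo_{\mathcal D}^\times$. Extend it by zero to the compact group $\mathcal D^\times/\varpi^\BZ$. It is then a finite linear combination of irreducible characters. By the Jacquet--Langlands character identity \cite{DKV84}, there is a linear combination $\pi$ of discrete series of $G_n$ such that $\Phi_\pi=[\varphi]$ on irreducible polynomials.

By Lemma \ref{local}(1) we have $\Phi_\pi-[\varphi']\in\CI_n$ for some $\varphi'$. Then $\varphi-\varphi'$ vanishes on irreducible polynomials, so $[\varphi]-[\varphi']\in\CI_n$ by Lemma \ref{local}(2). Hence $[\varphi]\in\Phi_\pi+\CI_n\subset\CQ_n$. The second assertion now follows from Lemma \ref{local}(1).
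\end{proof}

\subsection{The germs at the involutions}
Formula \eqref{w} only involves $\Phi_\pi$ at split polynomials, so we regard $w$ as a functional on $\CQ$.

\begin{lem}\label{germs}
The limit \eqref{w} exists, and $w:\CQ\to\BC$ is an algebra homomorphism. For $\varphi\in C^\infty(\CP_n)$ we have
$$w([\varphi])=\begin{cases}\varphi(T-1)+\varphi(T+1)&\text{if }n=1,\\ |2|\,\varphi(T^2-1)&\text{if }n=2,\\ 0&\text{if }n\geq3.\end{cases}$$
\end{lem}

\begin{proof}
As $t\to1$, $D(zt)^{1/2}$ tends to $0$ unless the entries of $z$ are distinct. This gives the values on $[\varphi]$. A split separable polynomial of degree $n_1+n_2$ has $\binom{n_1+n_2}{n_1}$ factorizations into degrees $n_1$ and $n_2$, one for each subset of its roots of size $n_1$. So if the limit exists for $\Phi_1$ and $\Phi_2$, then it exists for $\Phi_1*\Phi_2$ and equals $w(\Phi_1)w(\Phi_2)$. Now apply Proposition \ref{generators}.
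\end{proof}

\section{The Orthogonal Model}
In this section we fix $V$ and put $H=\RO(V)$.

\subsection{Reduced lattices}
Let $\CB$ be the building of $\mathrm{PGL}(V)$, whose vertices are the homothety classes of lattices. For a vertex $x=[L]$ and $r\geq1$, put $K_r(x)=1+\varpi^r\End(L)$. For a simplex $\tau$, let $K_r(\tau)$ be the group generated by the $K_r(x)$ with $x\in\tau$.

Write $L^\vee$ for the dual of a lattice $L$, and call $L$ \emph{integral} if $L\subset L^\vee$. Let $L_x$ be the largest integral lattice in the class $x$, and let $h(x)$ be the length of $L_x^\vee/L_x$. Define the partially ordered set
$$D_x=\{M\text{ integral}\mid L_x\subsetneq M\subset\varpi^{-1}L_x\}.$$

Let $y$ be adjacent to $x$, and choose $M\in y$ with $L_x\subsetneq M\subsetneq\varpi^{-1}L_x$. If $M$ is integral, then $L_y=M$. Otherwise $L_y=\varpi M\subsetneq L_x$. So the lattices $L_y$ attached to the vertices of a simplex are totally ordered by inclusion. Consequently the simplices of $\CB$ correspond bijectively to the pairs $(x,c)$, where $x$ is a vertex and $c$ is a possibly empty chain in $D_x$. This orients the simplices $H$-equivariantly. It also shows that the stabilizer $H_\tau$ of a simplex $\tau$ is compact and fixes $\tau$ pointwise.

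Call $x$ \emph{reduced} if $\varpi L_x^\vee\subset L_x$. If $x$ is reduced, then so is $[M]$ for every $M\in D_x$. Hence the simplices $(x,c)$ with $x$ reduced form an $H$-stable subcomplex $\Sigma$. There are finitely many isometry classes of integral lattices with $h\leq n$, so $H\back\Sigma$ is finite.

For $j\geq0$, let $\CB_j$ be the union of $\Sigma$ and the simplices $(x,c)$ with $h(x)\leq j$. These subcomplexes exhaust $\CB$, and $\CB_0=\Sigma$. We obtain $\CB_j$ from $\CB_{j-1}$ by attaching a cone over $D_x$ for each non-reduced $x$ with $h(x)=j$.

For $r\geq2$, identify $K_{r-1}(x)/K_r(x)$ with $\End(L_x/\varpi L_x)$ by $1+\varpi^{r-1}X\mapsto X$. For $M\in D_x$, put $\bar M=\varpi M/\varpi L_x\subset L_x/\varpi L_x$. Then $K_r([M])\subset K_{r-1}(x)$, and its image in $\End(L_x/\varpi L_x)$ is
$$\Fn(M)=\{X\mid \mathrm{im}\,X\subset\bar M\subset\ker X\}.$$

\begin{lem}\label{cone}
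Let $x$ be a non-reduced vertex. There is an element $W\in D_x$, fixed by $H_x$, with the following properties.
\begin{enumerate}
\item $M+W\in D_x$ for every $M\in D_x$.
\item If $r\geq\mathrm{val}(2)+2$, then the image of $H\cap K_{r-1}(x)$ in $\End(L_x/\varpi L_x)$ contains $\Fn(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=L_x$. A Jordan splitting, which exists for all $p$ \cite[Section 91]{OM63}, gives an orthogonal decomposition $L=L_1\perp L_2$ with
$$\varpi L_1^\vee\subset L_1,\qquad\langle L_2,L_2\rangle\subset\varpi^2\Fo .$$
Here $L_1^\vee$ is the dual of $L_1$ in its own span. Since $x$ is not reduced, $L_2\neq0$. Put
$$W=L_1\oplus\varpi^{-1}L_2=L+(\varpi^{-1}L\cap\varpi L^\vee).$$
The first expression shows that $W\in D_x$, and the second that $H_x$ fixes $W$. Assertion (1) follows from $\langle\varpi^{-1}L_2,\varpi^{-1}L\rangle\subset\Fo$.

For (2), note that $\bar W=L_2/\varpi L_2$. So $\Fn(W)$ is the image of the elements $1+X$ with $X\in\varpi^{r-1}\Hom(L_1,L_2)$. Let $X^*$ be the adjoint of such an $X$. For $u\in L_2$ and $v\in L_1$ we have $\langle X^*u,v\rangle=\langle u,Xv\rangle\in\varpi^{r+1}\Fo$. Hence $X^*L_2\subset\varpi^{r+1}L_1^\vee\subset\varpi^rL_1$. The operator $Y=X-X^*$ is skew-adjoint, so its Cayley transform
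$$(1+Y/2)(1-Y/2)^{-1}=1+Y+\sum_{k\geq2}2^{1-k}Y^k$$
lies in $H$. By the assumption on $r$, it is congruent to $1+X$ modulo $\varpi^r\End(L)$.
\end{proof}

Any subset of $D_x$ that contains $W$ and is stable under $M\mapsto M+W$ is a contractible poset, because $M\leq M+W\geq W$. We will use this twice.

\subsection{The Euler--Poincar\'e function}
Fix a Haar measure on $H$ and put
$$f_V=\sum_{\tau\in H\back\Sigma}(-1)^{\dim\tau}\vol(H_\tau)^{-1}1_{H_\tau}.$$
Let $t\in H$ have separable characteristic polynomial $P$. The algebra $A=F[t]\simeq F[T]/(P)$ carries the involution $u\mapsto\bar u$ with $\bar t=t^{-1}$. The centralizer of $t$ in $H$ is the abelian group
$$Z_t=\{u\in A\mid u\bar u=1\}.$$
We call $t$ and $P$ \emph{elliptic} if $Z_t$ is compact. This means that the involution preserves each field factor of $A$. In that case we give $Z_t$ total volume $1$.

\begin{lem}\label{orbital}
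The orbital integral $\int_{Z_t\back H}f_V(g^{-1}tg)\,dg$ is $1$ if $t$ is elliptic, and $0$ otherwise.
\end{lem}

\begin{proof}
We follow the proof of \cite[Theorem 2]{K88}. The integral equals
\begin{equation}\label{euler}
\sum_{\tau\in Z_t\back\Sigma^t}(-1)^{\dim\tau}\vol(Z_t\cap H_\tau)^{-1}.
\end{equation}
This sum is finite because the conjugacy class of $t$ is closed. If $t$ is not compact, then $\Sigma^t$ is empty and $t$ is not elliptic.

Suppose that $t$ is compact. Then $\CB^t$ is nonempty and convex, hence contractible. It is obtained from $\Sigma^t$ by successively attaching cones over the posets $D_x^t$, for non-reduced $x$ fixed by $t$. These posets are contractible by Lemma \ref{cone}(1). So $\Sigma^t$ is contractible.

Choose a discrete cocompact subgroup $\Gamma\simeq\BZ^k$ of $Z_t$. It acts freely on $\Sigma^t$, and \eqref{euler} equals $\chi(\Gamma\back\Sigma^t)/\vol(\Gamma\back Z_t)$. The space $\Gamma\back\Sigma^t$ has the homotopy type of a torus of dimension $k$. Its Euler characteristic is therefore $1$ if $k=0$, and $0$ otherwise.
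\end{proof}

\section{Parabolic Induction}

\subsection{Standard modules}
\begin{prop}\label{induction}
Let $\pi$ be the standard module \eqref{standard}, where $\sigma_i$ is a representation of $G_{n_i}$. Then
$$H_*(\RO(V),\pi)=\bigoplus_{V_1\perp\cdots\perp V_k\simeq V}\ \bigotimes_{i=1}^kH_*(\RO(V_i),\sigma_i),$$
where the sum is over the tuples of isometry classes with $\dim V_i=n_i$.
\end{prop}

\begin{proof}
Let $H=\RO(V)$, and let $\theta$ be the involution of $\GL(V)$ whose fixed group is $H$. Put $\rho=\bigotimes_i\sigma_i\nu^{s_i}$. The group $H$ has finitely many orbits on the flags $\CF=(\CF_1\subset\cdots\subset\CF_k)$ with $\dim\CF_i/\CF_{i-1}=n_i$. Accordingly, $\pi|_H$ has a finite filtration with one graded piece
$$\mathrm{ind}_{H_Q}^H(\rho\otimes\delta_Q^{1/2}),\qquad H_Q=H\cap Q,$$
for each orbit, where $Q$ is the stabilizer of a flag $\CF$ in the orbit.

The group $Q$ contains a $\theta$-stable maximal split torus \cite{HW93}. This gives a decomposition $V=\bigoplus_{i,j}W_{ij}$ such that $\CF_i=\bigoplus_{i'\leq i,\,j}W_{i'j}$, and such that $W_{ij}$ is orthogonal to every summand other than $W_{ji}$. Put $n_{ij}=\dim W_{ij}=n_{ji}$.

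Suppose that $n_{ij}=0$ for all $i\neq j$. By Witt's theorem, these orbits are classified by the tuples $V_i=W_{ii}$ in the statement. They are open, and $H_Q=\prod_i\RO(V_i)$. As $\nu$ is trivial on $\RO(V_i)$, they contribute the right-hand side. It remains to show that every other orbit has zero homology.

Write $Q\cap\theta(Q)=L\ltimes U$ with $L=\prod_{i,j}\GL(W_{ij})$. The Lie algebra $\mathfrak u$ of $U$ is the sum of the blocks $\Hom(W_{ij},W_{i'j'})$ with $i'\leq i$, $j'\geq j$ and $(i',j')\neq(i,j)$. The involution $\theta$ sends this block to $\Hom(W_{j'i'},W_{ji})$. We have $H_Q=L^\theta\ltimes U^\theta$, where
$$L^\theta\simeq\prod_i\RO(W_{ii})\times\prod_{i<j}\GL(W_{ij}).$$
Let $Q'$ be the image of $Q\cap\theta(Q)$ in $\prod_i\GL(\CF_i/\CF_{i-1})$. It is a parabolic subgroup with Levi factor $L$, and its unipotent radical consists of the blocks with $i'=i$ and $j'>j$. The involution sends these blocks into the unipotent radical of $Q$. So $U^\theta$ surjects onto the unipotent radical of $Q'$. By \eqref{shapiro}, the homology of our graded piece is
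\begin{equation}\label{piece}
H_*(L^\theta,r_{Q'}(\rho)\otimes\mu),\qquad\mu=\delta_Q^{1/2}\delta_{Q'}^{1/2}\delta_{H_Q}^{-1}.
\end{equation}

We compute $\mu$. The character $\delta_Q\delta_{Q'}$ comes from $\mathfrak u$ together with the blocks with $i'<i$ and $j'<j$. The involution sends the sum of the latter blocks to its dual, so this sum contributes trivially on $L^\theta$. Hence $\mu^2$ is the quotient of the absolute values of the determinants of $L^\theta$ on the $(-1)$- and $(+1)$-eigenspaces of $\theta$ in $\mathfrak u$. Two blocks exchanged by $\theta$ contribute equally to both eigenspaces. The $\theta$-stable blocks are $\Hom(W_{ji},W_{ij})=W_{ij}\otimes W_{ij}$ with $i<j$. Their $(-1)$- and $(+1)$-eigenspaces are $\mathrm{Sym}^2W_{ij}$ and $\wedge^2W_{ij}$. Therefore
$$\mu(l)=\prod_{i<j}|\det(l|_{W_{ij}})| .$$

Let $z$ act on $W_{ij}$ by $\varpi^{j-i}$. It is central in $L^\theta$, and it contracts the unipotent radical of $Q'$. By Casselman's criterion, its eigenvalues on $r_{Q'}(\bigotimes_i\sigma_i)$ have absolute value at most $1$. The twist by $\prod_i\nu^{s_i}$ and the character $\mu$ multiply these eigenvalues by
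$$q^{-\sum_{i<j}n_{ij}(j-i)(s_i-s_j+1)},$$
which is less than $1$ if some $n_{ij}$ with $i<j$ is nonzero. In that case $z-1$ is invertible on $r_{Q'}(\rho)\otimes\mu$, and \eqref{piece} vanishes.
\end{proof}

\subsection{Vanishing of the higher homology}
\begin{prop}\label{vanishing}
If $\pi$ is a standard module of $G_n$, then $H_i(\RO(V),\pi)=0$ for all $i>0$ and all $V$.
\end{prop}

\begin{proof}
We use induction on $n$. By Proposition \ref{induction}, the assertion holds for standard modules with at least two factors. So let $\sigma$ be an essentially discrete series with central character $\omega$, attached to a segment of length $k$. Put $H=\RO(V)$. By \cite[Theorem 3.6]{A95}, there is an exact sequence
$$0\to\sigma\to I^1\to\cdots\to I^{k-1}\to\hat\sigma\to0 .$$
Here $I^j$ is the direct sum of the representations $I_Q^{G_n}(r_Q(\sigma))$, over the standard parabolic subgroups $Q$ with $j+1$ blocks. The representation $\hat\sigma$ is irreducible, with the same cuspidal support as $\sigma$, and $\hat\sigma=\sigma$ if $k=1$.

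By \cite[9.5]{Ze80}, each nonzero $r_Q(\sigma)$ is a tensor product of essentially discrete series with decreasing exponents. So each $I^j$ is a direct sum of standard modules with at least two factors, and has no higher homology. It follows that
$$H_i(H,\sigma)\simeq H_{i+k-1}(H,\hat\sigma)\qquad(i\geq1).$$

Consider the category of representations of $G_n$ with central character $\omega$. The cuspidal support of $\hat\sigma$ has $k$ factors, so $\hat\sigma$ has projective dimension $k-1$ in this category \cite[Section III.3]{SS97}. Its projective objects are direct summands of sums of representations compactly induced from open subgroups that are compact modulo the center. Since $H$ meets the center in $\{\pm1\}$, these restrict to projective representations of $H$. Thus $H_j(H,\hat\sigma)=0$ for $j\geq k$, which proves the proposition.
\end{proof}

\section{The Trace Formula}
We again fix $V$ and put $H=\RO(V)$.

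\subsection{The spectral expansion}
\begin{thm}\label{spectral}
Let $\pi$ be a representation of $G_n$ of finite length. Let $r\geq\mathrm{val}(2)+2$ be so large that $\pi$ is generated by its $K_r(x)$-fixed vectors, for one and hence every vertex $x$. Then $H_*(H,\pi)$ is finite dimensional, and
\begin{equation}\label{trace}
\EP(\pi,V)=\sum_{\tau\in H\back\Sigma}(-1)^{\dim\tau}\dim\pi^{H_\tau K_r(\tau)} .
\end{equation}
\end{thm}

\begin{proof}
For a subcomplex $Y$ of $\CB$, let $C(Y)=\bigoplus_{\tau\in Y}\pi^{K_r(\tau)}$ be the cellular chain complex. By \cite[Theorem II.3.1]{SS97} (see also \cite[Theorem 2.4]{MS10}), $C(\CB)$ is a resolution of $\pi$. The groups $H_\tau$ are compact and open in $H$, so its terms are projective representations of $H$. Hence $H_*(H,\pi)$ is the homology of $C(\CB)_H$. The complex $C(\Sigma)_H$ is finite dimensional, and its Euler characteristic is the right-hand side of \eqref{trace}. It therefore suffices to show that $(C(\CB_j)/C(\CB_{j-1}))_H$ is exact for all $j\geq1$.

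This complex is the direct sum of the complexes $(C_x)_{H_x}$, over the $H$-orbits of non-reduced vertices $x$ with $h(x)=j$, where
$$C_x=\bigoplus_{c\text{ a chain in }D_x}\pi^{K_r(x,c)} .$$
Here the empty chain is allowed, and $c$ sits in degree $\#c$.

Decompose $\pi^{K_r(x)}=\bigoplus_\xi\pi^\xi$ according to the characters $\xi$ of the abelian group $K_{r-1}(x)/K_r(x)$. By the trace pairing, we view $\xi$ as an element of $\End(L_x/\varpi L_x)$. The character $\xi$ is trivial on $\Fn(M)$ if and only if $\xi\bar M\subset\bar M$. Let $D_x^\xi$ be the set of $M\in D_x$ with this property. Then
$$C_x=\bigoplus_\xi\pi^\xi\otimes\widetilde C(D_x^\xi),$$
where $\widetilde C$ denotes the augmented chain complex of a poset, shifted by one.

The group $U=H\cap K_{r-1}(x)$ is normal in $H_x$. It fixes all the simplices $(x,c)$ and acts on $\pi^\xi$ through $\xi$. So $(C_x)_U$ is the sum of the terms for which $\xi$ is trivial on $U$. For such a $\xi$, Lemma \ref{cone}(2) gives $W\in D_x^\xi$. By Lemma \ref{cone}(1), $D_x^\xi$ is then stable under $M\mapsto M+W$, so it is contractible. Thus $(C_x)_U$ is exact. Since $H_x$ is compact, $(C_x)_{H_x}$ is exact as well.
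\end{proof}

\subsection{The geometric expansion}
Let $\Gamma_{ell}(V)$ be the set of elliptic conjugacy classes of $H$, in both components. Give it the measure $dt$ for which the map $u\mapsto ut$ from $Z_t$ preserves measure near $u=1$. Let $D^H(t)$ be the absolute value of the determinant of $1-\mathrm{Ad}(t)$ on $\mathrm{Lie}(H)/\mathrm{Lie}(Z_t)$. We write $P_g$ for the characteristic polynomial of $g$.

\begin{thm}\label{geometric}
For $\pi\in\CR_n$, the number $\EP(\pi,V)$ depends only on $\Phi_\pi$. If $\Phi_\pi=[\varphi]$ with $\varphi\in C^\infty(\CP_n)$, then
$$\EP(\pi,V)=\int_{\Gamma_{ell}(V)}D^H(t)\,\varphi(P_t)\,dt .$$
\end{thm}

\begin{proof}
By linearity, \eqref{trace} holds for $\pi\in\CR_n$ and all large $r$. The number $\dim\pi^{H_\tau K_r(\tau)}$ is the average of the locally integrable function $\Theta_\pi$ over the compact open subgroup $H_\tau K_r(\tau)$. This proves the first assertion.

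Suppose that $\Phi_\pi=[\varphi]$, so that $\Theta_\pi(g)=\varphi(P_g)$ for almost all compact $g$. Only finitely many $\tau$ occur in \eqref{trace}. So for large $r$ we have $\varphi(P_{gk})=\varphi(P_g)$ for all these $\tau$, all $g\in H_\tau$ and all $k\in K_r(\tau)$. Then \eqref{trace} becomes
$$\EP(\pi,V)=\int_Hf_V(g)\,\varphi(P_g)\,dg .$$
The elements with separable characteristic polynomial have full measure in both components of $H$. The Weyl integration formula and Lemma \ref{orbital} finish the proof.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{main 1} and \ref{main 2}}

\subsection{The multiplicity formula}
For $\pi\in\CR_n$, put
$$E(\pi)=\sum_V\gamma(V)\,\EP(\pi,V).$$

\begin{prop}\label{formula}
For all $\pi\in\CR_n$ we have $E(\pi)=(\beta/2)^n\,w(\pi)$.
\end{prop}

\begin{proof}
The Weil index is multiplicative on orthogonal sums. So Proposition \ref{induction} shows that the value of $E$ on the standard module \eqref{standard} is $\prod_iE(\sigma_i\nu^{s_i})$. Hence $E$ is an algebra homomorphism $\CR\to\BC$. By Theorem \ref{geometric}, it factors through $\CQ$. The right-hand side also defines a homomorphism $\CQ\to\BC$, by Lemma \ref{germs}. By Proposition \ref{generators}, it suffices to compare the two on the elements $[\varphi]$. For these,
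\begin{equation}\label{signed}
E([\varphi])=\sum_V\gamma(V)\int_{\Gamma_{ell}(V)}D^{\RO(V)}(t)\,\varphi(P_t)\,dt .
\end{equation}

Fix an elliptic polynomial $P$ and put $A=F[T]/(P)$. Let $A_0$ be the subalgebra fixed by the involution. The pairs $(V,t)$ with $P_t=P$ are classified, up to isomorphism, by the classes $c\in A_0^\times/\{u\bar u\mid u\in A^\times\}$. The pair attached to $c$ is $V_c=A$, with the form $\tr_{A/F}(cu\bar v)$ and with $t$ acting as multiplication by $T$.

The group $Z_t$ and the map $u\mapsto P_{ut}$ on it do not depend on $c$. Neither does $D^{\RO(V)}(t)$, because the Lie algebra of $\RO(V)$ is $\wedge^2V$. So the measures in \eqref{signed} are all pulled back from one measure $dP$ on the set of elliptic polynomials, and
$$E([\varphi])=\int\varphi(P)\Big(\sum_c\gamma(V_c)\Big)dP .$$

Suppose that $P$ has an irreducible factor other than $T\pm1$. The corresponding field factor $K$ of $A$ is a quadratic extension of its fixed field $K_0$. The corresponding orthogonal summand of $V_c$ comes, by the trace, from a multiple of the norm form of $K/K_0$. Multiplying the $K_0$-component of $c$ by a non-norm changes the sign of $\gamma(V_c)$. Hence $\sum_c\gamma(V_c)=0$. So only the divisors of $T^2-1$ contribute to \eqref{signed}. We compare with Lemma \ref{germs}.

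If $n\geq3$, both sides are zero. If $n=1$, then $\RO(V)=\{\pm1\}$ for every $V$, and
$$E([\varphi])=\tfrac\beta2\big(\varphi(T-1)+\varphi(T+1)\big)=\tfrac\beta2\,w([\varphi]).$$

If $n=2$, then $E([\varphi])=C\varphi(T^2-1)$ for a constant $C$. To find $C$, take $\varphi=1$, which comes from the trivial representation $\mathbf 1$. By Lemma \ref{weil}, $C=\EP(\mathbf 1,V_2^+)$. The group $\RO(V_2^+)$ is $F^\times\rtimes\BZ/2\BZ$. The homology of $F^\times$ is one dimensional in degrees $0$ and $1$ and zero in other degrees, and $\BZ/2\BZ$ acts by $-1$ in degree $1$. So $C=1$. On the other hand, \eqref{beta} gives
$$(\beta/2)^2\,w([\varphi])=\tfrac\kappa4\,|2|\,\varphi(T^2-1)=\varphi(T^2-1).$$
This proves the proposition.
\end{proof}

\subsection{The proof of Theorem \ref{main 2} and Theorem \ref{main 1}}
The finiteness assertion in Theorem \ref{main 2} is contained in Theorem \ref{spectral}. Since $\RO(aV)=\RO(V)$, Lemma \ref{weil} applies to $e(V)=\EP(\pi,V)$. Together with Proposition \ref{formula} and \eqref{beta}, it gives
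$$\EP(\pi,V_n^+)-\EP(\pi,V_n^-)=2^{-n}\beta^{2\lfloor n/2\rfloor}\,w(\pi)=b_n\,w(\pi).$$
For a standard module, $\EP(\pi,V)=m(\pi,V)$ by Proposition \ref{vanishing}. This proves Theorem \ref{main 2}.

An irreducible generic representation is a standard module \cite[Theorem 9.7]{Ze80}. So Theorem \ref{main 1}(1) follows, and Theorem \ref{main 1}(2) then follows from \eqref{whittaker}.

\subsection{The proof of Theorem \ref{main}}
Let $\pi$ be irreducible and generic, written as in \eqref{standard}. It is clear that (1) implies (2).

Assume (2). By Proposition \ref{induction} in degree $0$, each $\sigma_i$ has a nonzero linear form that is invariant under some $\RO(V_i)$. This group contains $-1$, so $\pi$ is metic.

Assume (3). The twist by $\nu^{s_i}$ does not change a character on compact elements. So Lemma \ref{germs} and Corollary \ref{positive} give $w(\pi)=\prod_iw(\sigma_i)>0$. By Theorem \ref{main 1}(1),
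$$m(\pi,V_n^+)>m(\pi,V_n^-)\geq0 .$$
This proves (1), and completes the proof of Theorem \ref{main}.

\begin{rmk}
As an illustration, consider the Steinberg representation $\St_n$. For the trivial representations, $E(\mathbf 1_n)$ equals $\beta$, $1$ and $0$ when $n=1$, $n=2$ and $n\geq3$ respectively. Up to unramified twists of the factors, $\sum_j(-1)^j\,\St_j\times\mathbf 1_{n-j}=0$ in $\CR_n$ for $n\geq1$. Hence $\sum_nE(\St_n)X^n=(1-\beta X+X^2)^{-1}$, and for every $p$ we obtain
$$m(\St_n,V_n^+)-m(\St_n,V_n^-)=\sum_{j=0}^{\lfloor n/2\rfloor}(-1)^j\binom{n-j}{j}\kappa^{\lfloor n/2\rfloor-j}.$$
If $p$ is odd, then $\kappa=4$, and this number is $n+1$ for even $n$ and $(n+1)/2$ for odd $n$. This agrees with \cite{WZ24}.
\end{rmk}

\end{document}
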